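\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,eucal,tikz-cd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Grp}{\mathrm{Grp}_{\mathbf{E}_2}}
\newcommand{\Hopf}{\mathrm{Hopf}_{\mathbf{E}_2}}
\newcommand{\Tate}{\mathrm{coAlg}_{\mathrm{Tate}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Ph}{\widehat{P}}

\begin{document}

\title{Hopf algebras and $L_n^f$-local spaces}
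\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heuts identified the $v_n$-periodic homotopy theory of pointed spaces with that of Lie algebras in $T(n)$-local spectra. We give a model that sees several heights at once. For all $0\le m\le n$, we prove that the homotopy theory obtained by inverting the maps that are $v_i$-periodic equivalences for every $m\le i\le n$ is equivalent to that of connected $\mathbf{E}_2$-Hopf algebras in Tate ind-coalgebras. The case $m=0$ is Bousfield's $L_n^f$-local homotopy theory of highly connected spaces. For $m=n$ these Hopf algebras are equivalent to Lie algebras, whereas for $1\le m<n$ no reduced operad provides a model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Quillen's rational homotopy theory \cite{quillen} describes simply-connected rational spaces in three ways: by Lie algebras, by cocommutative coalgebras, and by cocommutative Hopf algebras. The third description records the chains on the loop space. It is tied to the first by the theorem of Milnor and Moore \cite{milnormoore}.

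Rational homotopy groups are the case $n=0$ of the $v_n$-periodic homotopy groups, which exist at every height by the periodicity theorem \cite{hopkinssmith}. Building on work of Bousfield, of Kuhn, and of Eldred--Heuts--Mathew--Meier \cite{ehmm}, Heuts \cite{heutslie} proved that the Lie model persists at each height $n\geq 1$. Inverting the $v_n$-periodic equivalences of pointed spaces produces the homotopy theory of Lie algebras in $T(n)$-local spectra.

This theorem treats the heights one at a time, and so forgets how the monochromatic layers of a space are attached to each other. The homotopy theory that retains all layers up to height $n$, together with their gluing, is that of Bousfield's $L_n^f$-local spaces \cite{bousfieldtelescopic}. The problem of going beyond a single height is raised in the survey \cite{heutssurvey}, and to our knowledge no model for this theory in stable terms has been given for general $n$. The first two of Quillen's descriptions do not extend as they stand. There is no model by algebras over a reduced operad (Proposition \ref{prop:nogo}), and the passage to coalgebras fails to be fully faithful already at a single height. We show that the third description does extend, if one takes loops twice:

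\emph{For any range of heights $m\le i\le n$, the homotopy theory of spaces in that range is equivalent to the homotopy theory of connected $\mathbf{E}_2$-Hopf algebras in Tate ind-coalgebras.}

The precise statement is Theorem \ref{thm:main}. The functor sends a space $X$ to the $L_n^f$-local suspension spectrum of $\Omega^2X$. For $m=n$ the Tate data disappear and we obtain Heuts' theory in Hopf algebra form (Corollary \ref{cor:lie}). The main ingredient is a formula for the periodic homotopy groups of $X$, at any positive height, as a colimit of suspension spectra of powers of $\Omega^2X$. Two loops suffice for every prime and every height, and zero loops do not. We do not know whether one loop is enough.

\section{Main results}
\label{sec:main}

We work with $\infty$-categories as in \cite{htt,ha}. We write $\cS_*$ and $\Sp$ for pointed spaces and spectra, $X\langle c\rangle$ for the $c$-connected cover of $X$, and $\cE^\omega$ for the compact objects of an $\infty$-category $\cE$. Fix a prime $p$ and integers $0\le m\le n$.

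For $i\ge1$, let $V$ be a finite $p$-torsion complex of type $i$ with a $v_i$ self-map $v\colon\Sigma^eV\to V$, where $e>0$. The associated telescopic functor \cite{kuhn} is
\[
\Phi_v\colon\cS_*\to\Sp,\qquad \Phi_v(X)=\varinjlim_k\Sigma^{-ke}\Sigma^\infty\Map_*(V,X).
\]
It preserves finite limits and filtered colimits, and $\pi_*\Phi_vX=v^{-1}\pi_*(X;V)$. A map $f$ is a \emph{$v_i$-periodic equivalence} if $\Phi_v(f)$ is an equivalence, a condition independent of $V$ and $v$. If $W$ is a finite complex of type at most $i$, then $W\wedge v$ is again a $v_i$ self-map of a type $i$ complex. Hence:
\begin{equation}
\label{eq:detect}
\text{$f$ is a $v_i$-periodic equivalence if and only if $\Map_*(W,f)$ is one.}
\end{equation}
The $v_0$-periodic homotopy groups of a simply-connected space are its rational homotopy groups.

Choose finite suspension spaces $V_1,\dots,V_{n+1}$, with $V_j$ of type $j$ and with nondecreasing connectivities, and put $d=\mathrm{conn}(V_{n+1})+1$. Let $\cL$ be the $\infty$-category of $d$-connected $p$-local pointed spaces $X$ for which $\Map_*(V_{n+1},X)$ is contractible. It is called $\cL_n^f$ in \cite{heutslie}.

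\begin{definition}
The $\infty$-category $\cS^d_{[m,n]}$ is the full subcategory of $\cL$ on the spaces whose $v_i$-periodic homotopy groups vanish for $0\le i<m$. We abbreviate it to $\cM$. Replacing $V_{n+1}$ by $\Sigma^2V_{n+1}$ defines $\cS^{d+2}_{[m,n]}$.
\end{definition}

For $m=0$ we have $\cM=\cL$. For $m\ge1$, the $\infty$-category $\cM$ is the localization of $\cS_*$ at the maps that are $v_i$-periodic equivalences for all $m\le i\le n$ (Lemma \ref{lem:generation}), so it does not depend on $d$. For $m=n\geq 1$ it is the $\infty$-category $\cS_{v_n}$ of \cite{heutslie}. The stabilization of $\cM$ is the $\infty$-category $\Sp_{[m,n]}$ of $L_n^f$-local spectra that are $T(i)$-acyclic for $i<m$.

The Lie algebra model cannot be extended to more than one height. The following is an easy consequence of a theorem of Bousfield.

\begin{proposition}
\label{prop:nogo}
Suppose $m<n$ and $n\ge2$. Then $\cM$ is not equivalent to the $\infty$-category of algebras over a reduced operad in a stable presentably symmetric monoidal $\infty$-category.
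\end{proposition}

Our model uses Heuts' theory of Tate coalgebras \cite[Introduction and Chapter 1]{heutsgoodwillie}. To $\cM$ that theory attaches a tower of pointed compactly generated $\infty$-categories $\cP_k\cM$ and compatible functors $\Sigma_k^\infty\colon\cM\to\cP_k\cM$. These have the following properties:
\begin{itemize}
\item[(G1)] All functors in the tower preserve colimits and compact objects. The first stage $\cP_1\cM$ is the stabilization, and $\cP_j(\cP_k\cM)\simeq\cP_j\cM$ for $j\le k$.
\item[(G2)] The unit of the adjunction $(\Sigma^\infty_k,\Omega^\infty_k)$ is the Goodwillie approximation $\id_\cM\to P_k\id_\cM$. The identity functor of $\cP_k\cM$ is $k$-excisive.
\end{itemize}
The compact objects of $\cP_k\cM$ are described in stable terms as $k$-truncated \emph{Tate coalgebras}. Such an object is a compact $E\in\Sp_{[m,n]}$ with coherently cocommutative comultiplications
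\[
\delta_j\colon E\to(E^{\otimes j})^{h\Sigma_j},\qquad 2\le j\le k.
\]
It comes with coherent homotopies identifying the composites $E\to(E^{\otimes j})^{t\Sigma_j}$ with the inductively defined Tate diagonals. Put
\[
\Tate^{\mathrm{fin}}=\varprojlim_k(\cP_k\cM)^\omega,\qquad \Tate^{\mathrm{ind}}=\mathrm{Ind}(\Tate^{\mathrm{fin}}).
\]
The functors $\Sigma_k^\infty$ assemble to a colimit-preserving functor $C\colon\cM\to\Tate^{\mathrm{ind}}$, which equips $L_n^f\Sigma^\infty X$ with its diagonal.

Fix a finite $d$-connected suspension $W$ of type $m$, taking $W=S^{d+1}$ if $m=0$. Let $\bT\subset\cS_*$ be the full subcategory on the finite wedges of $2$-spheres. An \emph{$\mathbf{E}_2$-group} in an $\infty$-category $\cE$ with finite products is a product-preserving functor $H\colon\bT^{\mathrm{op}}\to\cE$. We also write $H$ for its underlying object $H(S^2)$. By the recognition principle \cite[Section 5.2.6]{ha}, this agrees with the notion of a grouplike $\mathbf{E}_2$-monoid. In particular, the $\mathbf{E}_2$-groups in spaces are the functors $\Map_*(-,X)$ for simply-connected $X$.

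\begin{definition}
A Tate ind-coalgebra is \emph{connected} if it lies in the subcategory $\cD\subseteq\Tate^{\mathrm{ind}}$ generated under colimits by $C(L_n^fW)$. The $\infty$-category of \emph{connected $\mathbf{E}_2$-Hopf algebras} is
\[
\Hopf(\Sp_{[m,n]})=\Grp(\cD).
\]
\end{definition}

For $m=0$ the condition says that a coalgebra is built from cells of dimension greater than $d$, with attaching maps allowed to be arbitrary maps of coalgebras. These need not come from maps of spaces. In this case every finite Tate coalgebra becomes connected after finitely many suspensions (Proposition \ref{prop:connected}).

\begin{theorem}
\label{thm:main}
For all $0\le m\le n$, the assignment $X\mapsto C(\Omega^2X)$ defines an equivalence of $\infty$-categories
\[
\cS^{d+2}_{[m,n]}\simeq\Hopf(\Sp_{[m,n]}).
\]
\end{theorem}

The periodic homotopy groups of $X$ can be read off from its Hopf algebra by a single formula, valid at all heights $1\le i\le n$:
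\[
\Phi_v(X)\simeq\int^{S\in\bT}\Phi_v(S)\otimes L_n^f\Sigma^\infty\Map_*(S,X).
\]
Here $\Map_*(S,X)$ is a finite power of $\Omega^2X$. The formula is Proposition \ref{prop:coend}, combined with the facts that $\Phi_v(S)$ is $L_n^f$-local and that $L_n^f$ is smashing.

The proof of Theorem \ref{thm:main} does not use the Lie algebra model. Combining the two gives a $T(n)$-local theorem of Milnor--Moore type, in which only ordinary coalgebras appear.

\begin{corollary}
\label{cor:lie}
Let $n\ge1$. Then $\mathrm{Lie}(\Sp_{T(n)})$ is equivalent to the $\infty$-category of $\mathbf{E}_2$-groups in those commutative ind-coalgebras in $\Sp_{T(n)}$ that are generated under colimits by trivial coalgebras.
\end{corollary}

\begin{remark}
The closest earlier results are the following. Bousfield showed that $T(n)$-homology equivalences of $H$-spaces are $v_n$-periodic equivalences; see Barkan--Heuts--Shi \cite{bhs} for sharp forms of this. These results detect equivalences, but do not describe mapping spaces or an essential image. Heuts \cite[Theorem 2.10]{heutslie} compared $\cS_{v_n}$ with coalgebras up to convergence of the Goodwillie tower. Heine \cite{heine} proved a derived Milnor--Moore theorem in the rational setting. Shi \cite{shi} embedded $\mathrm{Lie}(\Sp_{T(n)})$ in the inverse limit of the $\infty$-categories of $\mathbf{E}_k$-algebras by means of higher enveloping algebras. We also recall announcements by Heuts, partly joint with Brantner, Hahn and Yuan, about Hopf algebras and Goodwillie convergence for $H$-spaces at a single height. We do not use these and claim no priority for the case $m=n$. The new content of Theorem \ref{thm:main} lies in the cases $m<n$.
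\end{remark}

We will deduce Theorem \ref{thm:main} from the following general principle, proved in Section \ref{sec:groups}. Recall that the linearization of a reduced functor $K$ is $P_1K=\varinjlim_b\Omega^bK\Sigma^b$.

\begin{theorem}
\label{thm:rigidity}
Let $F\colon\cE\to\cE'$ be a functor between pointed compactly generated $\infty$-categories, with right adjoint $R$. Suppose that $F$ preserves compact objects and finite products, and that the unit induces an equivalence $P_1(\id_\cE)\to P_1(RF)$. Then for every $\mathbf{E}_2$-group $H$ in $\cE$ and every compact $A\in\cE$, the map
\[
\Map(A,H)\to\Map(A,RFH)
\]
is a $v_i$-periodic equivalence for all $i\ge1$.
\end{theorem}

In Section \ref{sec:tower} we verify these hypotheses for $C$ using the theorem of Arone and Mahowald, and we treat height zero by a separate argument. Section \ref{sec:hopf} completes the proofs and discusses what remains open.

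\section{The homotopy theory of spaces in a range of heights}
\label{sec:spaces}

Write $L_n^f$ for $p$-localization followed by nullification with respect to $V_{n+1}$. We use the following results of Bousfield \cite{bousfieldlocalization,bousfieldtelescopic} and Heuts, in the form given in \cite[Section 3.1 and Proposition 3.18]{heutslie}.
\begin{itemize}
\item[(B1)] On $d$-connected spaces, $L_n^f$ is left adjoint to the inclusion of $\cL$, and this inclusion preserves filtered colimits. The unit is a $v_i$-periodic equivalence for $0\le i\le n$.
\item[(B2)] A map in $\cL$ is an equivalence if and only if it is a $v_i$-periodic equivalence for $0\le i\le n$.
\item[(B3)] The functor $\lambda\colon\cS_*\to\cL$ given by $\lambda X=L_n^f(X\langle d\rangle)$ preserves finite limits and filtered colimits.
\item[(B4)] The functor $L_n^f\Sigma^\infty$ exhibits $L_n^f\Sp$ as the stabilization of $\cL$.
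\end{itemize}

The next lemma adapts the treatment of the case $m=n$ in \cite[Section 3.2]{heutslie}.

\begin{lemma}
\label{lem:generation}
The subcategory $\cM\subseteq\cL$ is generated under colimits by the compact object $L_n^fW$. The inclusion $\iota\colon\cM\to\cL$ preserves colimits, compact objects and finite products, and its right adjoint $r$ preserves filtered colimits. If $m\ge1$, then $r\lambda$ exhibits $\cM$ as the localization of $\cS_*$ at the maps that are $v_i$-periodic equivalences for all $m\le i\le n$.
\end{lemma}
\begin{proof}
The case $m=0$ is clear, so let $m\ge1$. Let $\mathcal{V}\subseteq\cL$ be generated under colimits by $L_n^fW$, and let $r$ be right adjoint to its inclusion. Since $L_n^fW$ is compact, the inclusion preserves compact objects and $r$ preserves filtered colimits.

By (B1) and (B2) at height $m-1$, a $d$-connected space has trivial $v_i$-periodic homotopy groups for all $i<m$ if and only if $L_{m-1}^f$ annihilates it. This class of spaces is closed under pointed colimits and under $L_n^f$. It contains $W$ by \cite[Theorem 9.15]{bousfieldlocalization}, because $W$ and $V_m$ are suspensions of the same type and $W$ is at least as connected. Thus $\mathcal{V}\subseteq\cM$.

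For $X\in\cL$ the counit $rX\to X$ induces an equivalence on $\Map_*(W,-)$. By \eqref{eq:detect} it is a $v_i$-periodic equivalence for $m\le i\le n$. If $X\in\cM$, then (B2) shows that it is an equivalence. So $\mathcal{V}=\cM$. Closure under finite products is evident from the definition of $\cM$.

Finally, for any pointed space $X$, the natural zigzag
\[
X\leftarrow X\langle d\rangle\to\lambda X\leftarrow r\lambda X
\]
consists of $v_i$-periodic equivalences for $m\le i\le n$. It consists of equivalences when $X\in\cM$. By (B2), the functor $r\lambda$ inverts the maps in question. Restriction to $\cM$ is therefore inverse to precomposition with $r\lambda$ on functors that invert these maps.
\end{proof}

The stabilization of a pointed compactly generated $\infty$-category $\cE$ is the ind-completion of $\varinjlim(\cE^\omega\xrightarrow{\Sigma}\cE^\omega\to\cdots)$. So Lemma \ref{lem:generation} and (B4) identify the stabilization of $\cM$ with the localizing subcategory of $L_n^f\Sp$ generated by $L_n^f\Sigma^\infty W$. This is $\Sp_{[m,n]}$.

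\begin{lemma}
\label{lem:loops}
The double loop space functor is an equivalence $\cS^{d+2}_{[m,n]}\simeq\Grp(\cM)$.
\end{lemma}
\begin{proof}
The subcategory $\cM\subset\cS_*$ is full and closed under finite products. So $\Grp(\cM)$ is equivalent to the $\infty$-category of simply-connected spaces $X$ with $\Omega^2X\in\cM$. This condition says that $X$ is $(d+2)$-connected and $p$-local, that $\Map_*(\Sigma^2V_{n+1},X)$ is contractible, and that the $v_i$-periodic homotopy groups of $X$ vanish for $i<m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nogo}]
Let $\mathcal{O}$ be a reduced operad in $\mathcal{A}$. The stabilization functor of $\mathrm{Alg}_{\mathcal{O}}(\mathcal{A})$ is the functor of derived indecomposables, with values in $\mathcal{A}$; see \cite{basterramandell} and \cite{heutskoszul}. The free algebra functor is a section of it, so it is essentially surjective.

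Put $j=\max(m,1)$, so that $1\le j<n$ and $K(j)\in\Sp_{[m,n]}$. If $K(j)\simeq L_n^f\Sigma^\infty X$, then $X$ is $K(n)$-acyclic but not $K(j)$-acyclic. But every $K(n)$-acyclic space is $K(j)$-acyclic \cite[Theorem 1.1]{bousfieldKn}. So the stabilization functor of $\cM$ is not essentially surjective.
\end{proof}

\section{Periodic homotopy groups of $\mathbf{E}_2$-groups}
\label{sec:groups}

In this section we prove Theorem \ref{thm:rigidity}. Fix a $v_i$ self-map $v\colon\Sigma^eV\to V$ with $i\ge1$.

\subsection{A colimit formula for telescopic functors}

The monadicity theorem of \cite{ehmm} rests on the fact that $\Phi_v$ preserves geometric realizations of highly connected spaces. We need the following strengthening.

\begin{lemma}
\label{lem:sifted}
The restriction of $\Phi_v$ to simply-connected spaces preserves sifted colimits.
\end{lemma}
\begin{proof}
It preserves filtered colimits, so it suffices to treat geometric realizations \cite[Corollary 5.5.8.17]{htt}. Choose $c>\dim V$. On $c$-connected spaces the functor $\Map_*(V,-)$ preserves geometric realizations \cite[Proposition 4.2]{ehmm}, and hence so does $\Phi_v$.

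Let $X_\bullet$ be a simplicial object in simply-connected pointed spaces. For $2\le j\le c$ there is a levelwise fiber sequence
\[
X_\bullet\langle j\rangle\to X_\bullet\langle j-1\rangle\to K(\pi_jX_\bullet,j).
\]
Its base is levelwise connected, so its realization is a fiber sequence \cite[Lemma 4.3]{ehmm}. The realization of the base is $\Omega^\infty$ of the $H\mathbb{Z}$-module $|\Sigma^jH\pi_jX_\bullet|$. The map $H\mathbb{Z}\otimes v$ is nilpotent for degree reasons, so $\Phi_v\Omega^\infty$ vanishes on $H\mathbb{Z}$-modules. It follows that $\Phi_v|X_\bullet\langle c\rangle|\simeq\Phi_v|X_\bullet|$. Since also $\Phi_v(X_k\langle c\rangle)\simeq\Phi_v(X_k)$ for each $k$, we are reduced to the $c$-connected case.
\end{proof}

\begin{proposition}
\label{prop:coend}
For simply-connected $X$ there is a natural equivalence
\[
\Phi_v(X)\simeq\int^{S\in\bT}\Phi_v(S)\otimes\Sigma^\infty\Map_*(S,X).
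\]
\end{proposition}
\begin{proof}
Consider the evaluation map
\[
\int^{S\in\bT}\Phi_v(S)\otimes\Sigma^\infty_+\Map_*(S,X)\to\Phi_v(X).
\]
For $X\in\bT$ it is an equivalence by the Yoneda lemma. Simply-connected spaces are generated under sifted colimits by $\bT$. Both sides preserve such colimits: the left because $\Omega^2$ and finite products do, the right by Lemma \ref{lem:sifted}. So the map is always an equivalence. Finally, $\Sigma^\infty\Map_*(S,X)$ is the cofiber of $\Sigma^\infty_+\Map_*(S,*)\to\Sigma^\infty_+\Map_*(S,X)$, and the first term contributes $\Phi_v(*)=0$ to the coend.
\end{proof}

\subsection{The formula in a compactly generated $\infty$-category}

Let $\cE$ be pointed and compactly generated. Its stabilization is the full subcategory of $\mathrm{Fun}((\cE^\omega)^{\mathrm{op}},\Sp)$ on the \emph{exact} presheaves, meaning those that take finite colimits to limits. This subcategory is closed under limits and colimits, and its inclusion has a left adjoint $\ell$.

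For $Z\in\cE$ define presheaves of spectra by
\[
\sigma(Z)(A)=\Sigma^\infty\Map(A,Z),\qquad\phi(Z)(A)=\Phi_v\Map(A,Z).
\]
A map from $\sigma(Z)$ to an exact presheaf $E$ is the same as a map $Z\to\Omega^\infty_\cE E$ in $\cE$. Thus $\ell\sigma(Z)\simeq\Sigma^\infty_\cE Z$. The presheaf $\phi(Z)$ is exact, because $\Phi_v$ preserves finite limits.

\begin{lemma}
\label{lem:internal}
For an $\mathbf{E}_2$-group $H$ in $\cE$ there are natural equivalences
\[
\Sigma^2\phi(H)\simeq\int^{S\in\bT}\Phi_v(S)\otimes\sigma(H(S))\xrightarrow{\ \simeq\ }\int^{S\in\bT}\Phi_v(S)\otimes\Sigma^\infty_\cE H(S),
\]
the second induced by the unit $\id\to\ell$.
\end{lemma}
\begin{proof}
For compact $A$, the functor $S\mapsto\Map(A,H(S))$ is an $\mathbf{E}_2$-group in spaces. It is therefore of the form $\Map_*(-,X_A)$ for a simply-connected space $X_A$ depending functorially on $A$. We have $\Omega^2X_A\simeq\Map(A,H)$, so $\Phi_v(X_A)\simeq\Sigma^2\phi(H)(A)$. Proposition \ref{prop:coend} gives the first equivalence.

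In particular the middle term is exact. The third term is exact because it is a colimit of exact presheaves. The map between them becomes an equivalence after applying $\ell$, since $\ell$ preserves colimits. So it is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Let $F^*$ denote restriction of presheaves along $F\colon\cE^\omega\to(\cE')^\omega$. It preserves colimits and exact presheaves. By adjunction, $F^*\sigma(Z')\simeq\sigma(RZ')$ and $F^*\phi(Z')\simeq\phi(RZ')$. For $Z\in\cE$ the universal property of $\ell$ gives a natural commutative square
\[
\begin{tikzcd}
\sigma(Z)\ar[r]\ar[d] & F^*\sigma(FZ)\ar[d]\\
\Sigma^\infty_\cE Z\ar[r] & F^*\Sigma^\infty_{\cE'}FZ,
\end{tikzcd}
\]
whose top arrow is induced by $Z\to RFZ$.

The bottom arrow is a map of spectrum objects of $\cE$. In a compactly generated $\infty$-category one has $\Omega^\infty\Sigma^\infty\simeq\varinjlim_b\Omega^b\Sigma^b$. Moreover $F$ preserves suspensions, and $R$ preserves limits and filtered colimits. So the $j$th term of this map is
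\[
P_1(\id_\cE)(\Sigma^jZ)\to P_1(RF)(\Sigma^jZ).
\]
By hypothesis, the bottom arrow is an equivalence.

Since $F$ preserves finite products, $FH$ is an $\mathbf{E}_2$-group in $\cE'$. Put $Z=H(S)$ in the square and form the coend against $\Phi_v(S)$. The vertical arrows become equivalences, by Lemma \ref{lem:internal} applied to $H$ and to $FH$. Hence so does the top arrow. By the same lemma, the top arrow becomes $\Sigma^2\phi(H)\to\Sigma^2\phi(RFH)$. Evaluating at $A$ proves the theorem.
\end{proof}

\section{The Goodwillie tower on finite complexes}
\label{sec:tower}

The $\infty$-category $\cD$ is compactly generated by $C(L_n^fW)$. By Lemma \ref{lem:generation}, the functor $C$ takes values in $\cD$. Write $R\colon\cD\to\cM$ for its right adjoint. It preserves filtered colimits because $C$ preserves compact objects, and it is conservative because $C(L_n^fW)$ generates $\cD$.

By (G2) and the definition of $\Tate^{\mathrm{fin}}$, we have $RC(Y)\simeq\varprojlim_kP_k\id_\cM(Y)$ for compact $Y$. We write $\Ph\colon\cL\to\cL$ for the functor $RC$ in the case $m=0$, and $P_kY$ for the Goodwillie tower of the identity of $\cS_*$ evaluated at $Y$.

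Goodwillie approximations commute with precomposition by colimit-preserving functors. They also commute with postcomposition by functors preserving finite limits and filtered colimits \cite[Section 6.1.1]{ha}. So (B1), (B3) and Lemma \ref{lem:generation} give
\begin{equation}
\label{eq:Phat}
\Ph(L_n^fY)\simeq\varprojlim_k\lambda P_kY\qquad\text{and}\qquad RC\simeq r\Ph\iota,
\end{equation}
where $Y$ is a finite $d$-connected complex. Both equivalences are compatible with the unit maps.

Call $X\in\cL$ \emph{good} if $X\to\Ph X$ is an equivalence. Good objects are closed under filtered colimits. Our only input on convergence is the following.

\begin{theorem}[Arone--Mahowald {\cite[Section 4]{aronemahowald}}]
\label{thm:AM}
Let $a>d$. For $k\ge2p^n$, the map $S^a\to P_kS^a$ is a $v_i$-periodic equivalence for all $0\le i\le n$. For $k>2p^n$, the spectrum $(\partial_k\id\otimes(\Sigma^\infty S^a)^{\otimes k})_{h\Sigma_k}$ is $L_n^f$-acyclic.
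\end{theorem}

By (B2) it follows that $L_n^fS^a$ is good for all $a>d$.

\subsection{Linearization}

\begin{proposition}
\label{prop:linear}
The map $P_1(\id_\cM)\to P_1(RC)$ is an equivalence.
\end{proposition}
\begin{proof}
By \eqref{eq:Phat} it suffices to treat $m=0$. Both functors are reduced and excisive and preserve filtered colimits. Consider the class of $Y\in\cL$ such that the map is an equivalence on $\Sigma^jY$ for all $j\ge0$. It is closed under filtered colimits, and it contains $L_n^fS^{d+1}$ because all suspensions of this object are good.

If $Y$ is the pushout of $Y_1\leftarrow Y_0\to Y_2$ and $K$ is reduced and excisive, then there is a natural fiber sequence
\[
K(Y)\to K(\Sigma Y_0)\to K(\Sigma Y_1)\times K(\Sigma Y_2).
\]
So the class is also closed under pushouts, and is therefore all of $\cL$.
\end{proof}

\subsection{Products}

We will compare the Goodwillie tower of a functor $A$ with the tower of the identity evaluated on $A(Y)$. The functors in this and the next subsection are defined on connected pointed spaces, take values in $\cS_*$, are reduced, and preserve filtered colimits. We write $\mathbf{D}_jK(Y)=(\partial_jK\otimes\Sigma^\infty Y^{\wedge j})_{h\Sigma_j}$. By \cite[Lemma 2.2]{goodwillie} there are natural fiber sequences
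\begin{equation}
\label{eq:principal}
P_jK\to P_{j-1}K\to\Omega^\infty\Sigma\mathbf{D}_jK.
\end{equation}

Call $K$ \emph{tame} if its derivatives are bounded below and, for each $j$, there is a constant $\kappa_j$ with the following property: for $c$ sufficiently large and $Y$ any $c$-connected space, the map $K(Y)\to P_jK(Y)$ is $((j+1)c-\kappa_j)$-connected. The identity is tame \cite{goodwillie}. The fiber of a map of tame functors is tame. So is $\Omega^\infty E$, whenever $E$ has a finite filtration by homogeneous functors with bounded below coefficients.

Call $A$ \emph{elementary} if it preserves $c$-connected spaces for all $c$, and $\Sigma^\infty A$ has a finite filtration with quotients of the form $Y\mapsto\Sigma^\infty\Sigma^tY^{\wedge j}$, where $t\ge0$ and $j\ge1$. Examples are the identity, $Y\times Y$, $\Sigma Y^{\wedge q}$, and the stages $J_q(Y)$ of the James construction.

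\begin{lemma}
\label{lem:twotowers}
An elementary functor $A$ is tame. There is an equivalence
\[
\varprojlim_k\lambda P_k(A(Y))\simeq\varprojlim_j\lambda(P_jA)(Y)
\]
under $\lambda A(Y)$, natural in $A$ and $Y$.
\end{lemma}
\begin{proof}
Write $A_k=(P_k\id)\circ A$, and let $q$ bound the exponents $j$ occurring in the filtration of $\Sigma^\infty A$. The functor
\[
Y\mapsto(\partial_k\id\otimes(\Sigma^\infty A(Y))^{\otimes k})_{h\Sigma_k}
\]
has a finite filtration by homogeneous functors of degree at most $kq$ with bounded below coefficients. By \eqref{eq:principal} and induction on $k$, the functor $A_k$ is tame and $kq$-excisive.

For $c$-connected $Y$ with $c$ large, the map $A(Y)\to A_k(Y)$ is $((k+1)c-\kappa_k)$-connected, where $\kappa_k$ is the constant for the identity. So $P_jA\to P_jA_k$ is an equivalence for $j\le k$, by \cite[Proposition 1.6]{goodwillie}. Taking $k=j$ shows that $A$ is tame.

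Now consider the maps
\[
P_jA\to P_jA_k\leftarrow A_k.
\]
The first is an equivalence for $k\ge j$, and the second for $j\ge kq$. Both limits in the statement are therefore equivalent to $\varprojlim_{j,k}\lambda(P_jA_k)(Y)$.
\end{proof}

\begin{proposition}
\label{prop:products}
The functors $\Ph$ and $C\colon\cM\to\cD$ preserve finite products.
\end{proposition}
\begin{proof}
Both functors preserve the zero object. Since $\Ph$ preserves filtered colimits, it suffices to check that it preserves the product of $L_n^fY$ and $L_n^fY'$ for finite $d$-connected $Y$ and $Y'$. The pair $(Y,Y')$ is a retract of $(Y\vee Y',Y\vee Y')$, so we may assume $Y=Y'$.

Apply Lemma \ref{lem:twotowers} to $A(Y)=Y\times Y$ and its two projections to the identity. Since $P_jA\simeq P_j\id\times P_j\id$ and $\lambda$ preserves products, \eqref{eq:Phat} gives the claim for $\Ph$. It follows that $RC\simeq r\Ph\iota$ preserves finite products. As $R$ is conservative and preserves products, so does $C$.
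\end{proof}

\subsection{Height zero}

Theorem \ref{thm:rigidity} says nothing about rational homotopy groups. For these we need good finite approximations to rational Eilenberg--MacLane spaces. Odd spheres suffice in odd degrees, and in even degrees we use the James construction. The argument that transfers a fiber sequence on spheres to Goodwillie layers follows \cite[Section 4]{aronemahowald} and \cite[Section 2.1]{behrens}.

\begin{lemma}
\label{lem:james}
If $a>d$ is even and $q>1$ is a power of $p$, then $L_n^fJ_{q-1}(S^a)$ is good.
\end{lemma}
\begin{proof}
Let $B(Y)$ be the fiber of the James--Hopf map $\Omega\Sigma Y\to\Omega\Sigma Y^{\wedge q}$. That map is naturally constant on $J_{q-1}(Y)$, which gives a natural transformation $f\colon J_{q-1}\to B$. On even spheres $f$ is a $p$-local equivalence. This is the fibration of James and Toda; see \cite{neisendorfer}. It follows from the fact that the divided power algebra $H^*(\Omega S^{2t+1};\mathbb{Z}_{(p)})$ is free over $H^*(\Omega S^{2tq+1};\mathbb{Z}_{(p)})$ on its first $q$ divided powers.

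Let $K$ be the fiber of $f$. It is tame by Lemma \ref{lem:twotowers}, and it is $p$-locally trivial on even spheres. We claim that $\mathbf{D}_jK(S^{2t})$ is $p$-locally trivial for all $j$ and $t$. The Thom isomorphism gives
\[
H_*(\mathbf{D}_jK(S^{2t});\mathbb{Z}_{(p)})\cong H_{*-2tj}((\partial_jK)_{h\Sigma_j};\mathbb{Z}_{(p)}).
\]
All these spectra are bounded below, so it suffices to show that the groups on the right vanish. Suppose not. Take $j$ minimal such that $(\partial_jK)_{h\Sigma_j}$ has nonzero $p$-local homology, and let $u$ be the lowest degree in which it does. The layers below $j$ vanish $p$-locally on all even spheres. So, for large $t$, the Hurewicz theorem gives
\[
\pi_{2tj+u}P_jK(S^{2t})_{(p)}\ne0.
\]
But $K(S^{2t})\to P_jK(S^{2t})$ is $((j+1)(2t-1)-\kappa_j)$-connected, and this number exceeds $2tj+u$ for large $t$. This contradiction proves the claim.

Thus $f$ induces a $p$-local equivalence on each spectrum $\mathbf{D}_j$ evaluated at $S^a$. By \eqref{eq:principal}, (B3) and induction, $\lambda(P_jf)(S^a)$ is an equivalence for all $j$.

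Next, the map
\[
\lambda A(S^a)\to\varprojlim_j\lambda(P_jA)(S^a)
\]
is an equivalence for $A(Y)=\Sigma Y$ and for $A(Y)=\Sigma Y^{\wedge q}$, by Lemma \ref{lem:twotowers} and Theorem \ref{thm:AM}. Taking loops and fibers, it is an equivalence with $B$ in place of $A$. By the preceding paragraph it is then an equivalence for $A=J_{q-1}$. A last application of Lemma \ref{lem:twotowers} and \eqref{eq:Phat} completes the proof.
\end{proof}

\begin{proposition}
\label{prop:rational}
For an $\mathbf{E}_2$-group $H$ in $\cL$, the map $H\to\Ph H$ is a rational equivalence.
\end{proposition}
\begin{proof}
The rationalization of a connected $p$-local $H$-space is the telescope of its $p$th power map. Since $\Ph$ preserves finite products and filtered colimits, it follows that the rationalization of $H\to\Ph H$ is the map $H_\mathbb{Q}\to\Ph(H_\mathbb{Q})$. So we must show that $H_\mathbb{Q}$ is good.

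As a space, $H_\mathbb{Q}$ is a filtered colimit of finite products of spaces $K(\mathbb{Q},a)$ with $a>d$. By Proposition \ref{prop:products} it suffices to show that each of these is good. For odd $a$, the space $K(\mathbb{Q},a)$ is the telescope of the degree $p$ map on $L_n^fS^a$, so it is good. For even $a$, it is the rationalization of $J(S^a)$. Hence it is the colimit over $s$ of the telescopes of the self-maps of $L_n^fJ_{p^s-1}(S^a)$ induced by the degree $p$ map of $S^a$. It is good by Lemma \ref{lem:james}.
\end{proof}

\section{Hopf algebras}
\label{sec:hopf}

\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:products}, both $C$ and $R$ preserve finite products. They therefore induce an adjunction
\[
\begin{tikzcd}
\Grp(\cM)\ar[r,shift left,"C"] & \Grp(\cD).\ar[l,shift left,"R"]
\end{tikzcd}
\]
Let $H\in\Grp(\cM)$. Propositions \ref{prop:linear} and \ref{prop:products} show that $C$ satisfies the hypotheses of Theorem \ref{thm:rigidity}. Apply that theorem with $A=L_n^fW$. By \eqref{eq:detect}, the unit $H\to RCH$ is a $v_i$-periodic equivalence for $\max(m,1)\le i\le n$. For $i<m$ the $v_i$-periodic homotopy groups of both sides vanish. If $m=0$, the unit is also a rational equivalence by Proposition \ref{prop:rational}. In all cases (B2) shows that it is an equivalence.

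The triangle identity now shows that $R$ sends the counit to an equivalence. Since $R$ is conservative, the counit is an equivalence. So the adjunction is an equivalence, and Lemma \ref{lem:loops} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lie}]
Take $m=n$. By \cite[Theorem 2.10]{heutslie}, the $\infty$-category $\cP_k\cS_{v_n}$ is that of $k$-truncated commutative ind-coalgebras in $\Sp_{T(n)}$. Commutative coalgebras are the limit over $k$ of $k$-truncated ones; see the proof of \cite[Lemma 5.15]{heutslie}. Thus $\Tate^{\mathrm{ind}}$ is the $\infty$-category of commutative ind-coalgebras in $\Sp_{T(n)}$.

Let $\Theta$ be the left adjoint of the Bousfield--Kuhn functor. Its image generates $\cS_{v_n}$ under colimits, and $C\Theta$ is the trivial coalgebra functor \cite[Lemma 5.12]{heutslie}. So $\cD$ is generated under colimits by the trivial coalgebras. Now combine Theorem \ref{thm:main} with the equivalence $\cS_{v_n}\simeq\mathrm{Lie}(\Sp_{T(n)})$ of \cite[Theorem 2.6]{heutslie}.
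\end{proof}

\subsection{Some applications}

Although $C$ is not fully faithful, all the information it loses is also lost by suspending twice.

\begin{corollary}
The localized double suspension functor $\cM\to\cS^{d+2}_{[m,n]}$ factors through $C\colon\cM\to\cD$. For every finite $d$-connected complex $Y$, the map $L_n^fY\to L_n^f\Omega^2\Sigma^2Y$ factors naturally through $\varprojlim_k\lambda P_kY$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main}, the functor $C\Omega^2\colon\cS^{d+2}_{[m,n]}\to\cD$ is equivalent to the forgetful functor from $\Grp(\cD)$. It therefore has a left adjoint $U$. Then $UC$ is left adjoint to $RC\Omega^2\simeq\Omega^2$, which proves the first statement.

For the second, apply $\Ph$ to the given map. Its target is an $\mathbf{E}_2$-group in $\cL$, hence good by the proof of Theorem \ref{thm:main}. The claim follows from \eqref{eq:Phat}.
\end{proof}

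The next result justifies regarding membership of $\cD$ as a connectivity condition.

\begin{proposition}
\label{prop:connected}
Let $m=0$ and $A\in\Tate^{\mathrm{fin}}$. Then some suspension of $A$ is equivalent to $C(Y)$ for a compact $Y\in\cL$. In particular, it is connected.
\end{proposition}
\begin{proof}
Write $A_k$ for the image of $A$ in $\cP_k\cL$. Let $a>d$ and $k>2p^n$, and put $Z_k=\Sigma^\infty_kL_n^fS^a$. By (G1) and (G2), the map
\[
\Map(A_k,Z_k)\to\Map(A_{k-1},Z_{k-1})
\]
is induced by the natural transformation $\id\simeq P_k\id\to P_{k-1}\id$ of endofunctors of $\cP_k\cL$, evaluated at $Z_k$. This natural transformation is a principal fibration, as in \eqref{eq:principal}; see \cite[Theorem 6.1.2.4]{ha}. Since $\Omega^\infty_k\Sigma^\infty_k\simeq P_k\id_\cL$, its layer at $Z_k$ is the $L_n^f$-localization of the spectrum in Theorem \ref{thm:AM}, which is zero. So maps from any finite Tate coalgebra to $C(L_n^fS^a)$ can be computed in $\cP_{2p^n}\cL$.

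The stabilization of $\cP_{2p^n}\cL$ is $L_n^f\Sp$, and $A_{2p^n}$ is compact. It follows that
\[
\varinjlim_b\Map(\Sigma^bA,C(\Sigma^bY))\to\Map(A_1,L_n^f\Sigma^\infty Y)
\]
is an equivalence for $Y=L_n^fS^a$. Both sides are reduced and excisive in $Y$. As in the proof of Proposition \ref{prop:linear}, the map is therefore an equivalence for all compact $Y$.

After suspending $A$, we may assume that $A_1\simeq L_n^f\Sigma^\infty Y$ with $Y$ compact. We then obtain a map $\Sigma^bA\to C(\Sigma^bY)$ that is an equivalence on underlying spectra. Each functor $\cP_k\cL\to\cP_1\cL$ is conservative, because the identity of $\cP_k\cL$ is built by finitely many principal fibrations from homogeneous functors, and these factor through the stabilization. So the map is an equivalence.
\end{proof}

\subsection{The number of loops}

For $n\ge1$, the loops in Theorem \ref{thm:main} cannot be omitted. The $v_n$-periodic Goodwillie tower fails to converge on the double suspension of a finite type $n$ complex with a $v_n$ self-map; see \cite[Section 7]{heutssurvey} and \cite{brantnerheuts}. Hence $C\colon\cM\to\cD$ is not fully faithful.

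The one remaining case is that of a single loop, which would be the closest analogue of Quillen's Hopf algebra model. We have not been able to decide whether $C$ induces an equivalence on $\mathbf{E}_1$-groups. Our method does not apply to it. The functor $\Phi_v$ vanishes on wedges of circles, so Lemma \ref{lem:sifted} and Proposition \ref{prop:coend} have no analogue for connected spaces. We also leave open whether ind-coalgebras can be replaced by arbitrary Tate coalgebras. For full faithfulness, this would require the $L_n^f$-local Goodwillie tower of the identity to converge on all highly connected double loop spaces.

\begin{thebibliography}{99}

\bibitem{aronemahowald} G.~Arone and M.~Mahowald. The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres. \emph{Invent. Math.} 135 (1999), 743--788.

\bibitem{bhs} S.~Barkan, G.~Heuts, and Y.~Shi. On periodic homotopy and homology equivalences of spaces. arXiv:2604.10867, 2026.

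\bibitem{basterramandell} M.~Basterra and M.~A. Mandell. Homology and cohomology of $E_\infty$ ring spectra. \emph{Math. Z.} 249 (2005), 903--944.

\bibitem{behrens} M.~Behrens. \emph{The Goodwillie tower and the EHP sequence}. Mem. Amer. Math. Soc., 2012.

\bibitem{bousfieldlocalization} A.~K. Bousfield. Localization and periodicity in unstable homotopy theory. \emph{J. Amer. Math. Soc.} 7 (1994), 831--873.

\bibitem{bousfieldKn} A.~K. Bousfield. On $K(n)$-equivalences of spaces. In \emph{Homotopy invariant algebraic structures}, Contemp. Math. 239 (1999), 85--89.

\bibitem{bousfieldtelescopic} A.~K. Bousfield. On the telescopic homotopy theory of spaces. \emph{Trans. Amer. Math. Soc.} 353 (2001), 2391--2426.

\bibitem{brantnerheuts} L.~Brantner and G.~Heuts. The $v_n$-periodic Goodwillie tower on wedges and cofibres. arXiv:1612.02694.

\bibitem{ehmm} R.~Eldred, G.~Heuts, A.~Mathew, and L.~Meier. Monadicity of the Bousfield--Kuhn functor. arXiv:1707.05986.

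\bibitem{goodwillie} T.~G. Goodwillie. Calculus III: Taylor series. \emph{Geom. Topol.} 7 (2003), 645--711.

\bibitem{heine} H.~Heine. A derived Milnor--Moore theorem. arXiv:2408.06917.

\bibitem{heutsgoodwillie} G.~Heuts. \emph{Goodwillie approximations to higher categories}. Mem. Amer. Math. Soc., 2021. arXiv:1510.03304.

\bibitem{heutslie} G.~Heuts. Lie algebras and $v_n$-periodic spaces. \emph{Ann. of Math.} 193 (2021), 223--301. arXiv:1803.06325.

\bibitem{heutssurvey} G.~Heuts. Lie algebra models for unstable homotopy theory. arXiv:1907.13055.

\bibitem{heutskoszul} G.~Heuts. Koszul duality and a conjecture of Francis--Gaitsgory. arXiv:2408.06173.

\bibitem{hopkinssmith} M.~J. Hopkins and J.~H. Smith. Nilpotence and stable homotopy theory II. \emph{Ann. of Math.} 148 (1998), 1--49.

\bibitem{kuhn} N.~J. Kuhn. A guide to telescopic functors. \emph{Homology Homotopy Appl.} 10 (2008), 291--319.

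\bibitem{htt} J.~Lurie. \emph{Higher topos theory}. Princeton University Press, 2009.

\bibitem{ha} J.~Lurie. \emph{Higher algebra}. Available from the author's webpage, 2017.

\bibitem{milnormoore} J.~W. Milnor and J.~C. Moore. On the structure of Hopf algebras. \emph{Ann. of Math.} 81 (1965), 211--264.

\bibitem{neisendorfer} J.~Neisendorfer. \emph{Algebraic methods in unstable homotopy theory}. Cambridge University Press, 2010.

\bibitem{quillen} D.~Quillen. Rational homotopy theory. \emph{Ann. of Math.} 90 (1969), 205--295.

\bibitem{shi} Y.~Shi. Universal property of the Bousfield--Kuhn functor. arXiv:2410.01116.

\end{thebibliography}

\end{document}
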